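\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}

\title{Growth and co-amenability in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a subgroup of a finitely generated acylindrically hyperbolic group has full exponential growth rate, in any given word metric, if and only if it is co-amenable. The same criterion holds for statistically convex-cocompact actions with a strongly contracting element, including the action of the mapping class group on Teichm\"uller space. The proof compares the Poincar\'e series with its square near the critical exponent, and it needs neither a coding nor a boundary measure.
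\end{abstract}
\maketitle

\section{Introduction}
In negative curvature, one expects a subgroup to grow as fast as the ambient group exactly when the space of cosets is amenable. To make this precise, let a group $G$ act properly by isometries on a geodesic metric space $X$, fix $o\in X$, and write $|g|=d_X(o,go)$. The \emph{growth rate} of a non-empty subset $S\subseteq G$ is
\[\omega(S):=\limsup_{r\to\infty}\frac1r\log\#\{g\in S\,:\,|g|\le r\}.\]
A subgroup $H$ is \emph{co-amenable} if $H\backslash G$ carries a $G$-invariant mean. For normal $H$, this means that $G/H$ is amenable. The amenability problem asks for which actions the co-amenable subgroups are exactly those with $\omega(H)=\omega(G)$.

Grigorchuk \cite{Gri} and Cohen \cite{Coh} solved the problem for free groups, and Brooks \cite{Bro} did so for normal subgroups of convex cocompact Kleinian groups of large exponent. Roblin \cite{Rob} proved that an amenable quotient forces equality for actions on CAT$(-1)$ spaces. The converse is harder. It was obtained in increasing generality by Stadlbauer \cite{Sta}, by Dougall and Sharp \cite{DS}, and by Coulon, Dal'Bo and Sambusetti \cite{CDS}. The most general result known to us is due to Coulon, Dougall, Schapira and Tapie \cite{CDST}, who treat strongly positively recurrent actions on proper Gromov hyperbolic spaces.

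In all of these results $X$ is hyperbolic. Coulon \cite{Cou} extended Roblin's implication to actions with a strongly contracting element. To our knowledge the converse has remained open for such actions, and in particular for Teichm\"uller space. Word metrics on groups such as $\Out(F_n)$ present a further difficulty, since strong contraction is not available there. In this paper we prove both implications in both settings.

Some control of the action at infinity is necessary. We use the following condition, versions of which appear under various names in \cite{ACT,CDST,Yang}.

\begin{defn}\label{def:scc}
For a closed bounded set $K\ni o$, let $T_K$ be the set of $g\in G$ such that some geodesic from $K$ to $gK$ has its interior disjoint from $GK$. The action is \emph{statistically convex-cocompact} if $\omega(T_K)<\omega(G)<\infty$ for some $K$.
\end{defn}

Recall also that an isometric action of $G$ on a geodesic hyperbolic space $Y$ is \emph{acylindrical} if for every $\epsilon$ there are $N_0$ and $B_0$ such that, for any two points at distance at least $N_0$, at most $B_0$ elements of $G$ move both points by at most $\epsilon$. Such an action is \emph{non-elementary} if its orbits are unbounded and $G$ is not virtually cyclic. In that case $G$ is called \emph{acylindrically hyperbolic} \cite{Osin}.

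\begin{thm}\label{thm:main}
Suppose that one of the following holds.
\begin{enumerate}
\item[\textup{(1)}] $G$ is a finitely generated acylindrically hyperbolic group, and $X$ is its Cayley graph for any finite generating set.
\item[\textup{(2)}] $G$ is not virtually cyclic, and its action on $X$ is statistically convex-cocompact and has a strongly contracting element.
\item[\textup{(3)}] $G$ is the mapping class group of a closed orientable surface of genus at least $2$, and $X$ is Teichm\"uller space with the Teichm\"uller metric.
\end{enumerate}
Then a subgroup $H\le G$ satisfies $\omega(H)=\omega(G)$ if and only if $H$ is co-amenable.
\end{thm}

\begin{rem}
In genus $g$, the growth rate in case (3) is $6g-6$ by \cite{ABEM}. Thus the subgroups of exponent $6g-6$ are exactly the co-amenable ones. For example, the Torelli group has smaller growth rate than the mapping class group, both in Teichm\"uller space and in every word metric.
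\end{rem}

\begin{rem}
The criterion fails for $F_2\times F_2$ with its standard generators, where each factor has full growth rate. Without statistical convex-cocompactness it fails even in pinched negative curvature, since a parabolic subgroup can have full growth rate \cite{DOP}.
\end{rem}

All three cases follow from a single statement, which is also uniform in the subgroup. For a right $G$-set $\Omega$, we write $G_\xi$ for the stabilizer of $\xi\in\Omega$.

\begin{thm}\label{thm:general}
Let the action of $G$ on $X$ be statistically convex-cocompact. Assume that $G$ has a non-elementary acylindrical action on a geodesic hyperbolic space $Y$ such that $d_Y(o',go')\le C|g|+C$ for some $o'\in Y$, some $C$, and all $g\in G$. Then the following statements hold for every non-empty $G$-set $\Omega$.
\begin{enumerate}
\item[\textup{(1)}] If $\Omega$ has no invariant mean, then $\sup_{\xi\in\Omega}\omega(G_\xi)<\omega(G)$.
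\item[\textup{(2)}] If $\Omega$ has an invariant mean, then $\sup_{\xi\in\Omega}\omega(G_\xi)=\omega(G)$.
\end{enumerate}
\end{thm}

The uniformity gives an analogue of Corlette's gap theorem \cite{Cor}; for hyperbolic $X$, see \cite{CDS,CDST}.

\begin{cor}\label{cor:T}
In the setting of Theorem \ref{thm:main}, suppose that $G$ has property \textup{(T)}. Then there is an $\eta>0$ such that $\omega(H)\le\omega(G)-\eta$ for every subgroup $H$ of infinite index. This applies to every word metric on $\Out(F_n)$ for $n\ge5$.
\end{cor}

The main step is Proposition \ref{prop:insert}. Let $m_s$ be the probability measure on $G$ proportional to $e^{-s|g|}$. We show that, as $s$ decreases to $\omega(G)$, the measure $m_s$ is bounded by a constant multiple of $m_s*\delta_w*m_s$ outside a set of small measure, \emph{with a constant that does not depend on $w\in G$}. Averaging over $w$ then transfers the spectral gap of any random walk to $m_s$. The proposition is in the spirit of Kesten's pattern theorem \cite{Kes}.

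\subsection{Notation}
Proper means that $\{g:|g|\le r\}$ is finite for every $r$. We put $\omega=\omega(G)$ and $d(x,y)=|x^{-1}y|$ for $x,y\in G$. Lengths in $Y$ are written $\|g\|=d_Y(o',go')$, and all Gromov products are taken in $Y$:
\[(x|y)_p=\tfrac12\big(\|p^{-1}x\|+\|p^{-1}y\|-\|x^{-1}y\|\big).\]
We fix $\delta>0$ such that geodesic triangles in $Y$ are $\delta$-slim and
\begin{equation}\label{eq:hyp}
(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta.
\end{equation}
We write $A\ll B$ if $A\le CB$ for a constant $C$ depending only on the two actions and on choices fixed once and for all, and $A\asymp B$ if $A\ll B\ll A$.

For a right $G$-set $\Omega$, let $\pi$ be the representation on $\ell^2(\Omega)$ given by $(\pi(g)u)(\xi)=u(\xi g)$, and let $\pi(\nu)=\sum\nu(g)\pi(g)$ for a finite measure $\nu$. Since these operators have non-negative entries, $\nu\le\nu'$ implies $\|\pi(\nu)\|_{\rm op}\le\|\pi(\nu')\|_{\rm op}$. We use the standard equivalence of the following conditions (see \cite{Eym}): $\Omega$ has an invariant mean; $\Omega$ contains F\o lner sets; $\|\pi(\nu)\|_{\rm op}=1$ for every finitely supported probability measure $\nu$.

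\section{Counting in the ambient group}
In this section and the next we assume the hypotheses of Theorem \ref{thm:general}.

\subsection{Chains and their shadows}
We first replace geodesics of $X$ by sequences of group elements. Take $K$ as in Definition \ref{def:scc}. After rescaling $Y$, we may fix $c_0\ge2\diam K+1$ such that
\begin{equation}\label{eq:lip}
\|g\|\le|g|+c_0\qquad\text{for all }g\in G.
\end{equation}
Let $S_0=\{g:|g|\le c_0\}$ and $T=S_0T_KS_0$. Then $T$ is symmetric, it contains $S_0$, and $\omega(T)=\omega(T_K)<\omega$.

\begin{defn}
A \emph{chain} is a sequence of distinct elements $x_0,\dots,x_n$ of $G$, together with times $t_0<\dots<t_n$, such that for all $i,j$
\[\tau_i:=x_{i-1}^{-1}x_i\in T,\qquad \Delta_i:=t_i-t_{i-1}\ge1,\qquad \big|d(x_i,x_j)-|t_i-t_j|\big|\le c_0.\]
Its \emph{cost} is $\sum_i\Delta_i^2$.
\end{defn}

Left translates, reversals and consecutive subsequences of chains are chains. If $p$ lies on a chain from $x$ to $y$, then
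\begin{equation}\label{eq:add}
d(x,p)+d(p,y)\le d(x,y)+3c_0.
\end{equation}
Moreover, with $c_1=3+2c_0$, the bound \eqref{eq:lip} gives
\begin{equation}\label{eq:step}
2+\|\tau_i\|\le c_1\Delta_i.
\end{equation}

\begin{lem}\label{lem:chain}
For every $g\in G$ there is a chain from $1$ to $g$.
\end{lem}
\begin{proof}
Let $\gamma:[0,|g|]\to X$ be a geodesic from $o$ to $go$. By properness $Z=\gamma^{-1}(GK)$ is closed, and it contains $0$ and $|g|$. Put $t_0=0$ and $t_{i+1}=\min(Z\cap[t_i+1,\infty))$ for as long as this is defined, ending with $t_n$. Choose $x_i$ with $\gamma(t_i)\in x_iK$ and $x_0=1$. Finally, put $x_{n+1}=g$ and $t_{n+1}=t_n+1$. Since $|g|<t_{n+1}\le|g|+1$, the distance condition holds and the last step lies in $S_0$.

For $i<n$, let $t'=\max(Z\cap[t_i,t_i+1])$ and choose $x'$ with $\gamma(t')\in x'K$. Then $x_i^{-1}x'\in S_0$ and $x'^{-1}x_{i+1}\in T_K$, so $x_i^{-1}x_{i+1}\in T$. To make the points distinct, delete $x_{i+1},\dots,x_j$ whenever $x_i=x_j$ with $i<j$.
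\end{proof}

For $z\in G$, we measure progress towards $z$ in $Y$ by $\phi_z(x):=(x|z)_1\in[0,\|z\|]$. The triangle inequality gives
\begin{equation}\label{eq:phi}
\|z\|-\|x^{-1}z\|\le\phi_z(x)\le\|x\|,\qquad|\phi_z(x)-\phi_z(y)|\le\|x^{-1}y\|.
\end{equation}
We say that a pair $(x,y)$, or a chain from $x$ to $y$, \emph{crosses $[\alpha,\beta]$ towards $z$} if $\phi_z(x)\le\alpha$ and $\phi_z(y)\ge\beta$.

The next lemma is a form of a well-known consequence of acylindricity. Compare \cite{MS}, and see \cite{Choi} for the use of such statements in counting with word metrics.

\begin{lem}\label{lem:pinch}
There is an $N\ge1$ with the following property. For every $L$ there is a $D$ such that, if $(x,y)$ and $(x',y')$ cross the same interval $[r,r+N]$ towards the same $z$, and $d(x,y),d(x',y')\le L$, then $d(x,x')\le D$.
\end{lem}
\begin{proof}
Let $N_0\geq 0$ be given by acylindricity for $\epsilon=8\delta+4$, and put $N=N_0+8\delta+4$. Let $\gamma$ be a unit speed geodesic from $o'$ to $zo'$. If $\gamma(t)$ is within $2\delta$ of a geodesic $[o',xo']$, then the triangle inequality gives $\phi_z(x)\ge t-2\delta$. If it is within $2\delta$ of $[yo',zo']$, then $\phi_z(y)\le t+2\delta$. Quadrilaterals are $2\delta$-slim, so the points
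\[u=\gamma(r+2\delta+1),\qquad v=\gamma(r+N-2\delta-1)\]
are within $2\delta$ of every geodesic $[xo',yo']$. The same is true for $[x'o',y'o']$.

For each $g$ with $|g|\le L$ choose a geodesic $[o',go']$, and let $Z\subset Y$ be a finite set that is $1$-dense in their union. The points $x^{-1}u$, $x^{-1}v$, $x'^{-1}u$, $x'^{-1}v$ lie within $2\delta+1$ of some $p,q,p',q'\in Z$, respectively. Thus $d_Y(p,q)\ge N_0$, and $h=x^{-1}x'$ satisfies
\[d_Y(hp',p)\le4\delta+2,\qquad d_Y(hq',q)\le4\delta+2.\]
If $h_1$ and $h_2$ satisfy these inequalities for the same quadruple, then $h_1h_2^{-1}$ moves $p$ and $q$ by at most $8\delta+4$. Hence $h$ belongs to a finite set that depends only on $L$.
\end{proof}

In particular, two chains that cross a long interval at linear cost must come close to each other.

\begin{lem}\label{lem:meet}
For every $M$ there is a $D_M$ with the following property. Let $\Lambda\ge N$, and let two chains, each of cost at most $M\Lambda$, cross $[\alpha,\alpha+\Lambda]$ towards $z$. Then $d(p,q)\le D_M$ for some point $p$ of the first chain and some point $q$ of the second.
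\end{lem}
\begin{proof}
Put $\alpha_j=\alpha+jN$ for $0\le j<\lfloor\Lambda/N\rfloor$. On either chain, let $v$ be the first index with $\phi_z(x_v)\ge\alpha_j+N$, and let $u$ be the last index before $v$ with $\phi_z(x_u)\le\alpha_j$. Then $(x_u,x_v)$ crosses $[\alpha_j,\alpha_j+N]$, and we call $t_v-t_u$ the $j$th crossing time.

If $u<i\le v$, then $\phi_z(x_{i-1})-N<\alpha_j<\phi_z(x_i)$. So the $i$th step contributes to at most $2+\|\tau_i\|$ crossing times. By \eqref{eq:step}, the crossing times of the two chains add up to at most $2c_1M\Lambda$. There are at least $\Lambda/(2N)$ values of $j$, so for one of them both crossing times are at most $4c_1MN$. Now apply Lemma \ref{lem:pinch} with $L=4c_1MN+c_0$.
\end{proof}

\subsection{Joining elements}
We next fix a finite set of elements that can be used to form products without cancellation. This is a familiar device; see the extension lemma of \cite{Yang} and the separators of \cite{FS}.

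By \cite[Theorem 1.1]{Osin}, there are loxodromic elements $h_1,\dots,h_7$ with pairwise disjoint pairs of fixed points in $\partial Y$. Hence there is an $E_0$ such that $(h_i^n|h_j^n)_1\le E_0$ for all $i\ne j$ and all $n\in\mathbb Z$. Put $E_1=E_0+\delta$ and $E=E_1+2\delta$. We fix $F=\{h_1^n,\dots,h_7^n\}$ with $n$ so large that
\begin{equation}\label{eq:F}
\|f\|\ge N+8E+1\qquad\text{for all }f\in F,
\end{equation}
and we put $c_F=\max_{f\in F}|f|$.

Call a pair $(a,b)$ \emph{aligned} if $(a^{-1}|b)_1\le E_1$. By \eqref{eq:hyp}, for a given $g$, each of the pairs $(g,f)$, $(f,g)$ and $(g,f^{-1})$ fails to be aligned for at most one $f\in F$.

\begin{lem}\label{lem:aligned}
Suppose that $(g_j,g_{j+1})$ is aligned for $1\le j<n$ and that $\|g_j\|>2E$ for $1<j<n$. Then the products $p_j=g_1\cdots g_j$ satisfy $(p_i|p_k)_{p_j}\le E$ for $0\le i\le j\le k\le n$.
\end{lem}
\begin{proof}
We may assume that $0=i<j<k=n$. We claim that $(p_0|p_{j+1})_{p_j}\le E_1+\delta$. For $j=1$ this follows from alignment. If it holds for $j-1$, then
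\[(p_0|p_{j-1})_{p_j}=\|g_j\|-(p_0|p_j)_{p_{j-1}}>E_1+2\delta.\]
Since $(p_{j-1}|p_{j+1})_{p_j}\le E_1$, the claim for $j$ follows from \eqref{eq:hyp}. This settles the case $j=n-1$. For $j<n-1$, the same argument from the other end gives $(p_{j+1}|p_n)_{p_j}>E_1+2\delta$. The claim and \eqref{eq:hyp} then give $(p_0|p_n)_{p_j}\le E_1+2\delta$.
\end{proof}

In particular, for all $a,b\in G$ there is an $f\in F$ such that
\begin{equation}\label{eq:ext}
\|afb\|\ge\|a\|+\|f\|+\|b\|-4E.
\end{equation}
We call $x$ a \emph{marker} of $z$ if $z=xfy$ for some $f\in F$ and $y\in G$ with $\|z\|\ge\|x\|+\|f\|+\|y\|-8E$.

\begin{lem}\label{lem:marker}
There is a $B$ such that, for all $z\in G$ and $r\in\mathbb R$, at most $B$ markers $x$ of $z$ satisfy $r-1\le\|x\|\le r$.
\end{lem}
\begin{proof}
By \eqref{eq:phi} and \eqref{eq:F}, we have $\phi_z(x)\le r$ and $\phi_z(xf)\ge\|z\|-\|y\|\ge r+N$. So Lemma \ref{lem:pinch}, with $L=c_F$, bounds the distance between any two such markers. The claim follows by properness.
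\end{proof}

\subsection{The Poincar\'e series}
Put $\eta_0=\frac12(\omega-\omega(T))$. From now on $\omega<s<\omega+\eta_0$, and we write
\[R=\frac1{s-\omega},\qquad P(s)=\sum_{g\in G}e^{-s|g|},\qquad m_s(g)=\frac{e^{-s|g|}}{P(s)}.\]
Implied constants do not depend on $s$.

\begin{lem}\label{lem:upper}
For all $\Lambda\ge0$ we have $\sum_{\|a\|\le\Lambda}e^{-\omega|a|}\ll\Lambda+1$. Moreover, $P(s)\ll R$.
\end{lem}
\begin{proof}
To each pair $(a,b)$ with $\|a\|\le\Lambda$, assign a product $z=afb$ satisfying \eqref{eq:ext}. Then $a$ is a marker of $z$, so each $z$ arises from at most $7B(\Lambda+1)$ pairs. Since $|z|\le|a|+|b|+c_F$, we get
\[P(s)\sum_{\|a\|\le\Lambda}e^{-s|a|}\ll(\Lambda+1)P(s).\]
Dividing by $P(s)$ and letting $s\downarrow\omega$ proves the first claim. Splitting $G$ into the sets $jR\le|g|<(j+1)R$ and using \eqref{eq:lip}, we deduce that $P(s)\ll\sum_{j\ge0}e^{-j}\big((j+1)R+c_0+1\big)\ll R$.
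\end{proof}

For a bound in the other direction, we cut chains into pieces and sum over all words in those pieces. This is an operator version of the usual geometric series for weighted words in a free semigroup, as in \cite[\S2.1]{BHZ}.

\begin{lem}\label{lem:renewal}
There is a $c_2>0$ such that, for every $G$-set $\Omega$ and every $\xi\in\Omega$,
\[\omega(G_\xi)\le s-\min\Big\{\eta_0,\ \frac{c_2}{P(s)\,\|\pi(m_s)\|_{\rm op}}\Big\}.\]
In particular, $P(s)\asymp R$.
\end{lem}
\begin{proof}
Let $0<\eta\le\eta_0$, and fix a chain from $1$ to each $h\in G_\xi$. Then
\[e^{\eta|h|}\le e^{\eta c_0}\prod_ie^{\eta\Delta_i}=e^{\eta c_0}\sum_{I}\prod_{i\in I}(e^{\eta\Delta_i}-1)\le e^{\eta c_0}\sum_I\prod_{i\in I}\eta\Delta_ie^{\eta_0\Delta_i},\]
where $I$ runs over all sets of steps of the chain. A set $I=\{i_1<\dots<i_k\}$ gives a factorization
\[h=g_0\tau_{i_1}g_1\cdots\tau_{i_k}g_k\]
whose factors have total length at most $|h|+(2k+2)c_0$. The sequence of factors determines $h$. It also determines $I$, because the points of a chain are distinct. Define
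\[A=P(s)\pi(m_s),\qquad J=\sum_{\tau\in T}(|\tau|+c_0)\,e^{\eta_0(|\tau|+c_0)}e^{-\omega|\tau|}\,\pi(\tau).\]
Since $\omega-\eta_0>\omega(T)$, we have $\|J\|_{\rm op}\ll1$ independently of $\Omega$. The function $g\mapsto\langle\pi(g)\delta_\xi,\delta_\xi\rangle$ is the indicator of $G_\xi$, and so
\[\sum_{h\in G_\xi}e^{-(s-\eta)|h|}\le e^{\eta c_0}\sum_{k\ge0}e^{(2k+2)sc_0}\,\eta^k\,\big\langle A(JA)^k\delta_\xi,\delta_\xi\big\rangle.\]
For a sufficiently small constant $c_2$, the right side converges whenever $\eta\|A\|_{\rm op}\le c_2$. This proves the first claim. When $\Omega$ is a point, it says that $1/R\ge\min\{\eta_0,c_2/P(s)\}$. As $1/R<\eta_0$, we get $P(s)\ge c_2R$.
\end{proof}

For $0<\kappa<1$, let $\mathcal G=\mathcal G(\kappa,s)$ be the set of $g$ such that $\|g\|\ge\kappa R$ and some chain from $1$ to $g$ has cost at most $R/\kappa$. Note that $\mathcal G=\mathcal G^{-1}$.

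\begin{lem}\label{lem:typical}
We have $m_s(G\smallsetminus\mathcal G)\ll\kappa+1/R$.
\end{lem}
\begin{proof}
By Lemmas \ref{lem:upper} and \ref{lem:renewal}, the elements with $\|g\|<\kappa R$ have measure $\ll(\kappa R+1)/R$. Now fix a chain from $1$ to each $g$, and denote its cost by $\cost(g)$. Its $i$th step gives a factorization $g=a\tau_ib$ with $|a|+|\tau_i|+|b|\le|g|+4c_0$, and the three factors determine $g$ and $i$. Therefore,
\[\sum_g\cost(g)e^{-s|g|}\ll P(s)^2\sum_{\tau\in T}(|\tau|+c_0)^2e^{-\omega|\tau|}\ll R\,P(s).\]
By Markov's inequality, the elements with $\cost(g)>R/\kappa$ have measure $\ll\kappa$.
\end{proof}

\section{Counting in subgroups}
\subsection{Inserting an arbitrary element}
To apply Lemma \ref{lem:meet}, we need elements whose chains make linear progress in $Y$ at every scale.

\begin{defn}
An element $b$ is \emph{$M$-regular} if there is a chain from $1$ to $b$ with the following property: for each real $k$ with $1\le k\le\|b\|$, some initial subchain of cost at most $Mk$ ends at a point $x$ with $\|x^{-1}b\|\le\|b\|-k$.
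\end{defn}

We call $b$ a \emph{suffix} of $g$, and $a$ a \emph{prefix} of $g$, if $g=ab$ and $|a|+|b|\le|g|+3c_0$.

\begin{lem}\label{lem:regular}
For every $\kappa$ there are $M$ and $c_\kappa>0$, independent of $s$, such that the following holds. If $\mathcal S\subseteq\mathcal G$, and $\mathcal S^*$ is the set of $M$-regular suffixes of elements of $\mathcal S$, then $m_s(\mathcal S^*)\ge c_\kappa m_s(\mathcal S)$.
\end{lem}
\begin{proof}
Let $g\in\mathcal G$, take a chain $(x_i)$ from $1$ to $g$ of cost at most $R/\kappa$, and put $\psi_i=\|x_i^{-1}g\|$. Let $n=\lceil\|g\|\rceil-1$. For each integer $0\le j\le n$, let $i(j)\ge1$ be the first index with $\psi_i\le n-j$.

By \eqref{eq:step}, the function $j\mapsto i(j)$ takes a given value $i$ at most $c_1\Delta_i$ times. Since $n+1\ge\kappa R$, the Cauchy--Schwarz inequality shows that it takes at least $2\kappa'R$ values, where $\kappa'=\kappa^3/(2c_1^2)$. Call $j$ \emph{final} if $j=n$ or $i(j+1)>i(j)$. Thus there are at least $2\kappa'R$ final indices. They give distinct points $x_{i(j)}$, and they satisfy $\psi_{i(j)}>n-j-1$.

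Let $\sigma_j$ be the cost of the subchain from $x_0$ to $x_{i(j)}$, and put $M_0=1/(\kappa\kappa')$. Call $j$ \emph{slow} if $\sigma_{j'}-\sigma_j>M_0(j'-j)$ for some $j'$ with $j<j'\le n$. Working from left to right, we can cover the slow indices by disjoint intervals $[j,j')$ of this kind. Hence there are at most $R/(\kappa M_0)=\kappa'R$ of them.

Suppose that $j$ is final and not slow, and let $1\le k\le\psi_{i(j)}$. For $j'=\min\{n,j+\lceil k\rceil+1\}$ we have
\[\psi_{i(j')}\le n-j'\le\psi_{i(j)}-k,\qquad\sigma_{j'}-\sigma_j\le3M_0k.\]
So $x_{i(j)}^{-1}g$ is $M$-regular with $M=3M_0$. By \eqref{eq:add}, every $g\in\mathcal G$ therefore has at least $\kappa'R$ distinct $M$-regular suffixes. Summing over $g\in\mathcal S$ gives
\[\kappa'R\sum_{g\in\mathcal S}e^{-s|g|}\le e^{3sc_0}P(s)\sum_{b\in\mathcal S^*}e^{-s|b|},\]
and the lemma follows from $P(s)\ll R$.
\end{proof}

We come to the main estimate. The order of the quantifiers matters: $\theta$ is chosen before $w$.

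\begin{prop}\label{prop:insert}
For every $\epsilon>0$ there is a $\theta>0$ such that, for every $w\in G$, the set
\[\mathcal B_w=\{g\in G\,:\,(m_s*\delta_w*m_s)(g)<\theta\,m_s(g)\}\]
satisfies $m_s(\mathcal B_w)\le\epsilon$ for all $s$ sufficiently close to $\omega$.
\end{prop}
\begin{proof}
We may assume $\epsilon<1$. By Lemma \ref{lem:typical}, we can fix $\kappa$ such that $m_s(\mathcal G)\ge1-\epsilon/2$ for $s$ close to $\omega$. Let $M$ and $c_\kappa$ be as in Lemma \ref{lem:regular}. Let $\theta>0$, to be chosen at the end, and fix $w$. Define
\[W(g)=\sum_{(u,v)\,:\,uwv=g}e^{-s(|u|+|v|-|g|)},\]
so that $\mathcal B_w=\{g:W(g)<\theta P(s)\}$. If $a$ is a prefix of $g=ab$, then each factorization $a=uwv$ gives a factorization $g=uw(vb)$. Hence $W(a)\le e^{3sc_0}W(g)$.

Let $\mathcal A$ be the set of prefixes $a$ of elements of $\mathcal B_w\cap\mathcal G$ such that $a^{-1}$ is $M$-regular. Let $\mathcal C$ be the set of all $M$-regular elements. Since $m_s$ is symmetric, Lemma \ref{lem:regular} applied to $(\mathcal B_w\cap\mathcal G)^{-1}$ and to $\mathcal G$ gives
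\begin{equation}\label{eq:AC}
m_s(\mathcal A)\ge c_\kappa m_s(\mathcal B_w\cap\mathcal G),\qquad m_s(\mathcal C)\ge c_\kappa/2.
\end{equation}
Moreover,
\begin{equation}\label{eq:Wa}
W(a)\le e^{3sc_0}\theta P(s)\qquad\text{for all }a\in\mathcal A.
\end{equation}

Using \eqref{eq:ext} twice, assign to each $(a,b)\in\mathcal A\times\mathcal C$ a product $z=af_1wf_2b$, with $f_1,f_2\in F$, such that
\begin{equation}\label{eq:five}
\|z\|\ge\|a\|+\|f_1\|+\|w\|+\|f_2\|+\|b\|-8E.
\end{equation}
Then $a$ is a marker of $z$. With $\ell=\|w\|+2\max_{f\in F}\|f\|$, we also have
\begin{equation}\label{eq:two}
\|a\|\le\|z\|-\|b\|\le\|a\|+\ell.
\end{equation}
Our aim is to bound, for each $z$, the sum
\[\Sigma(z)=\sum_{(a',b')\mapsto z}e^{-s(|a'|+|b'|-|z|)}.\]
This sum is finite by Lemma \ref{lem:marker}. If it is non-empty, let $(a,b)$ be a pair mapping to $z$ with $\|a\|$ maximal. For any pair $(a',b')$ mapping to $z$, put
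\[\alpha=\|a'\|+\ell,\qquad\beta=\|a\|-8E,\qquad\Lambda=\beta-\alpha.\]

\emph{Pairs with $\Lambda<\ell$.} Here $\|a'\|$ lies in a fixed interval of length $2\ell+8E$. By Lemma \ref{lem:marker}, there are at most $49B(2\ell+8E+1)$ such pairs. By the triangle inequality, each contributes at most $e^{s(|w|+2c_F)}$. Their total contribution is therefore at most a constant $C_w$ that is independent of $z$ and $s$.

\emph{Pairs with $\Lambda\ge\ell$.} By \eqref{eq:F} we have $\Lambda\ge N+8E$. Write $z=a'f_1'wf_2'b'$ and $y=a'f_1'wf_2'$. We will find two chains of cost at most $2M\Lambda$ that cross $[\alpha,\beta]$ towards $z$.

First, apply the regularity of $a^{-1}$ with $k=\|a\|-\alpha=\Lambda+8E\le2\Lambda$. After translating and reversing, we get a chain from $1$ to $a$ with a terminal subchain of cost at most $2M\Lambda$ that starts at a point $x$ with $\|x\|\le\alpha$. By \eqref{eq:phi} and \eqref{eq:five},
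\[\phi_z(x)\le\alpha,\qquad\phi_z(a)\ge\|z\|-\|a^{-1}z\|\ge\beta.\]

Second, apply the regularity of $b'$ with $k=\beta-\|z\|+\|b'\|$. Here $k\le\|b'\|$ because $\beta\le\|z\|$, and \eqref{eq:two} for $(a',b')$ gives $\Lambda\le k\le\Lambda+\ell\le2\Lambda$. After translating, we get a chain from $y$ to $z$ with an initial subchain of cost at most $2M\Lambda$ that ends at a point $x'$ with $\|x'^{-1}z\|\le\|z\|-\beta$. By \eqref{eq:phi},
\[\phi_z(y)\le\|y\|\le\alpha,\qquad\phi_z(x')\ge\beta.\]

Lemma \ref{lem:meet} now gives a point $p$ on the chain from $1$ to $a$ and a point $q$ on the chain from $y$ to $z$ with $d(p,q)\le D_{2M}$. Exchanging the ends of the two chains and using \eqref{eq:add}, we obtain
\begin{align*}
|z|+d(y,a)&\le d(1,p)+d(q,z)+d(y,q)+d(p,a)+2D_{2M}\\
&\le|a|+|b'|+2D_{2M}+6c_0.
\end{align*}
Put $u=a'f_1'$ and $v=f_2'y^{-1}a$. Then $a=uwv$, and
\[|u|+|v|-|a|\le|a'|+|b'|-|z|+D',\qquad\text{where }D'=2D_{2M}+6c_0+2c_F.\]
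So the term of $\Sigma(z)$ indexed by $(a',b')$ is at most $e^{sD'}$ times the term of $W(a)$ indexed by $(u,v)$. Each term of $W(a)$ is used at most $49$ times, since $z$, $u$, $f_1'$ and $f_2'$ determine $(a',b')$.

Combining the two cases with \eqref{eq:Wa}, we find that
\[\Sigma(z)\le C_\kappa\theta P(s)+C_w,\]
where $C_\kappa$ does not depend on $w$, $\theta$, $z$ or $s$. Now $\sum_z\Sigma(z)e^{-s|z|}=P(s)^2m_s(\mathcal A)m_s(\mathcal C)$, and so \eqref{eq:AC} gives
\[\tfrac12c_\kappa^2\,m_s(\mathcal B_w\cap\mathcal G)\le C_\kappa\theta+\frac{C_w}{P(s)}.\]
We choose $\theta=\epsilon c_\kappa^2/(8C_\kappa)$. Since $P(s)\to\infty$ as $s\downarrow\omega$, we get $m_s(\mathcal B_w\cap\mathcal G)\le\epsilon/2$ for $s$ close to $\omega$, as required.
\end{proof}

\subsection{From amenability to growth}
We can now prove both parts of the general theorem.

\begin{proof}[Proof of Theorem \ref{thm:general}\textup{(1)}]
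Fix $c_3$ with $P(s)\le c_3R$, put $\epsilon=c_2/(4c_3)$, and take $\theta$ from Proposition \ref{prop:insert}. Since $\Omega$ has no invariant mean, some finitely supported probability measure $\nu$ has $\|\pi(\nu)\|_{\rm op}<1$. Replacing $\nu$ by a convolution power, we may assume that $\|\pi(\nu)\|_{\rm op}\le\epsilon\theta$.

Choose $s$ so close to $\omega$ that $2/R\le\eta_0$ and $m_s(\mathcal B_w)\le\epsilon$ for all $w$ in the support of $\nu$. By the definition of $\mathcal B_w$,
\[m_s\le\theta^{-1}\,m_s*\delta_w*m_s+m_s|_{\mathcal B_w}.\]
Averaging with respect to $\nu$ and applying $\pi$, we obtain
\[\|\pi(m_s)\|_{\rm op}\le\theta^{-1}\|\pi(m_s)\pi(\nu)\pi(m_s)\|_{\rm op}+\epsilon\le2\epsilon.\]
Lemma \ref{lem:renewal} now gives $\omega(G_\xi)\le s-2/R=\omega-1/R$ for every $\xi\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}\textup{(2)}]
By \eqref{eq:ext} and \eqref{eq:F}, for every $g$ there is an $f\in F$ with $\|gf\|>2E$. Hence, given $0<\omega'<\omega$, there are arbitrarily large $r\geq1$ such that the symmetric set
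\[V=\{g\in G:|g|\le r,\ \|g\|>2E\}\]
has at least $e^{\omega'r}$ elements.

A \emph{label} is a triple $(f,g,f')\in F\times V\times F$ such that $(f,g)$ and $(g,f'^{-1})$ are aligned. Its \emph{value} is $fgf'^{-1}$, and labels act on $\Omega$ through their values. Let $\mathcal L$ be the set of labels. The involution $(f,g,f')\mapsto(f',g^{-1},f)$ preserves $\mathcal L$ and inverts values. For each $g$, the entries $f$ and $f'$ are chosen independently, each in at least six ways. Thus $\#\mathcal L\ge\#V$, and at most one sixth of the labels have a given first entry.

By the F\o lner condition, there is a non-empty finite set $\Omega_0\subseteq\Omega$ such that more than two thirds of the pairs $(\xi,\lambda)\in\Omega_0\times\mathcal L$ satisfy $\xi\lambda\in\Omega_0$. Take $\Omega_0$ minimal with this property. Then every $\xi\in\Omega_0$ is kept in $\Omega_0$ by at least $\#\mathcal L/3$ labels. Indeed, otherwise deleting $\xi$ would remove fewer than $\frac23\#\mathcal L$ of the pairs just counted, by the involution, and this contradicts minimality.

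Fix $\xi\in\Omega_0$. Consider the sequences $\lambda_1,\dots,\lambda_n$ of labels such that $\xi\lambda_1\cdots\lambda_j\in\Omega_0$ for all $j$, and such that the first entry of $\lambda_{j+1}$ differs from the last entry of $\lambda_j$. There are at least $(\#\mathcal L/6)^n$ of them. Let $q_j$ be the product of the first $j$ values, and let $z=q_n$. Then $|z|\le n(r+2c_F)$.

Lemma \ref{lem:aligned} applies to the $3n$ factors of $z$, and it shows that $q_1,\dots,q_{n-1}$ are markers of $z$. By \eqref{eq:lip}, $\|q_j\|$ and $\|q_{j-1}\|$ differ by at most $r+2c_F+c_0$. So by Lemma \ref{lem:marker}, once $z$ and $q_{j-1}$ are known, there are $\ll r$ possibilities for $q_j$. Each value comes from at most $49$ labels. Consequently, for a constant $C$ independent of $r$ and $n$, our sequences give at least $(\#V/(Cr))^n$ distinct elements $z$.

All of these satisfy $\xi z\in\Omega_0$, so they lie in finitely many right cosets of $G_\xi$, which do not depend on $n$. Letting $n\to\infty$ gives
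\[\omega(G_\xi)\ge\frac{\omega'r-\log(Cr)}{r+2c_F}.\]
Since $r$ is arbitrarily large and $\omega'<\omega$ is arbitrary, the result follows.
\end{proof}

\section{Word metrics, contracting elements and Teichm\"uller space}
It remains to check the hypotheses of Theorem \ref{thm:general} in our three cases. Recall that a subset $A\subseteq X$ is \emph{strongly contracting} if there is a $C$ such that every geodesic at distance at least $C$ from $A$ has closest-point projection to $A$ of diameter at most $C$. An element $h$ is strongly contracting if $n\mapsto h^no$ is a quasi-isometric embedding of $\mathbb Z$ with strongly contracting image.

\begin{proof}[Proof of Theorem \ref{thm:main}]
In each case we apply Theorem \ref{thm:general} to $\Omega=H\backslash G$. The stabilizers are the conjugates of $H$, and they all have growth rate $\omega(H)$.

(1) Let $K$ be the closed unit ball about the identity. Then $GK=X$, so $T_K$ is finite. Since $G$ is finitely generated and contains a non-abelian free group, $0<\omega<\infty$. Every orbit map of $G$ is Lipschitz for the word metric, so any non-elementary acylindrical action will do.

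(2) We use a projection complex. Let $h$ be strongly contracting, let $\mathcal E$ be the maximal virtually cyclic subgroup containing $h$, and put $A=\mathcal Eo$. The translates of $A$, indexed by $G/\mathcal E$, are uniformly strongly contracting, and their closest-point projections satisfy the projection axioms of Bestvina, Bromberg and Fujiwara; see \cite{BBF}, and also \cite{ACT,Yang}. In particular, the projection of one translate to another has uniformly bounded diameter. The stabilizers of two distinct translates meet in a finite subgroup of a conjugate of $\mathcal E$, and such subgroups have bounded order.

Under these conditions, \cite{BBF} and \cite[\S\S3--4]{BBFS} provide the following. There are $G$-invariant numbers $d_{A_0}(A_1,A_2)$, within a bounded amount of the diameter of the projection of $A_1\cup A_2$ to $A_0$. For every large $Q$ there is an unbounded quasi-tree $Y$, whose vertices are the translates of $A$, such that $G$ acts acylindrically on $Y$ and
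\[d_Y(A_1,A_2)\le1+\#\{A_0\ne A_1,A_2\,:\,d_{A_0}(A_1,A_2)>Q\}.\]
This action is non-elementary because $G$ is not virtually cyclic.

If $Q$ is large and $d_{A_0}(A,gA)>Q$, then the projections of $o$ and $go$ to $A_0$ are more than $C$ apart. Hence a given geodesic $[o,go]$ passes within $C$ of $A_0$. By properness, a ball of radius $C+1$ in $X$ meets a uniformly bounded number of translates of $A$. It follows that $d_Y(A,gA)\ll|g|+1$.

(3) The action is statistically convex-cocompact. As observed in \cite{ACT}, this follows from the estimates of Eskin, Mirzakhani and Rafi \cite{EMR} for geodesics in the thin part, together with \cite{ABEM}. Take $Y$ to be the curve graph. By Masur and Minsky \cite{MM}, it is hyperbolic and unbounded, and the map sending a point of Teichm\"uller space to a shortest curve is coarsely Lipschitz and coarsely equivariant. The action on $Y$ is cobounded, and it is acylindrical by Bowditch \cite{Bow}.
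\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:T}]
Let $\Omega$ be the disjoint union of the sets $H\backslash G$ over all subgroups $H$ of infinite index. Then $\ell^2(\Omega)$ has no non-zero invariant vector. By property (T) it has no almost invariant vectors, so $\Omega$ has no invariant mean. Now apply Theorem \ref{thm:general}(1). For $n\ge5$, the group $\Out(F_n)$ is acylindrically hyperbolic by \cite{BF,Osin}, and it has property (T) by \cite{KKN,KNO}.
\end{proof}

\end{document}
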